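# The Komlós–Major–Tusnády approximation of the empirical distribution function in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every probability measure on $\mathbb R^d$, we couple the normalized empirical distribution function with a Brownian bridge so that the uniform error is $O(n^{-1/2}\log^d n)$. For $d\ge3$ the best previous rate was $n^{-1/6}$, up to logarithms. For the uniform law we determine the optimal rate up to one factor of $\log n$. We also improve the factor $\log^2n$ to $\log^{3/2}n$ in two classical results: the Kiefer process approximation of Komlós, Major and Tusnády, and Tusnády's bivariate theorem.

## 1. Introduction

Let $X_1,X_2,\dots$ be i.i.d. in $\mathbb R^d$ with law $P$ and distribution function $F$. Put
$$S_k(z)=\sum_{i\le k}\big(1\{X_i\le z\}-F(z)\big),\qquad z\in\mathbb R^d .$$
A *bridge* is a centered Gaussian process with covariance $F(z\wedge z')-F(z)F(z')$. We write $|\cdot|_\infty$ for the supremum norm.

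The strong approximation problem asks how small $|S_n-\sqrt n\,B|_\infty$ can be made by coupling the sample with a bridge $B$. Its sequential version compares $(S_k)_{k\le n}$ with the partial sums of i.i.d. bridges, that is, with a Kiefer process.

### Previous results

- For $d=1$, Komlós, Major and Tusnády [KMT] obtained the optimal error $\log n$. For the sequential problem they obtained $\log^2n$.
- For the uniform law on $[0,1]^2$, Tusnády [Tu] obtained $\log^2 n$. See [CL] for detailed proofs of both $\log^2n$ bounds.
- For the uniform law in higher dimension, Massart [Ma] and Rio [Ri] obtained $n^{1/2-1/(2d)}$. For arbitrary $P$, Borisov [Bor] obtained $n^{1/2-1/(4d-2)}$. Dedecker, Merlevède and Rio [DMR] obtained $n^{1/3}$ in every dimension, also for the sequential problem. These three bounds are stated up to logarithms.
- Beck [Be] proved the lower bound $\log^{(d-1)/2}n$ for the uniform law. He also showed that a power of $n$ is unavoidable if orthants are replaced by balls.

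See [CMU] for a recent account. To my knowledge, it has remained open whether a polylogarithmic error is possible for the uniform law when $d\ge3$, and for general $P$ when $d\ge2$.

### New results

**Theorem 1.** For $d,r\ge1$ there is $C=C(d,r)$ with the following property. For every $P$ on $\mathbb R^d$ and every $n\ge2$, each bound below holds with probability at least $1-n^{-r}$ under a suitable coupling.

(a) $|S_n-\sqrt n\,B|_\infty\le C\log^d n$, where $B$ is a bridge.

(b) $\max_{k\le n}\big|S_k-\sum_{i\le k}B_i\big|_\infty\le C\log^{d+1/2}n$, where the $B_i$ are i.i.d. bridges.

(c) $|S_n-\sqrt n\,B|_\infty\le C\log^{d-1/2}n$, provided $d\ge2$ and the first coordinate of $X_1$ is independent of the other coordinates.

The case $d=1$ of (a) is the theorem of [KMT], which we do not reprove. Part (b) with $d=1$ and part (c) with $d=2$ improve the two classical $\log^2n$ bounds. The couplings may depend on $r$.

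**Theorem 2.** Let $P$ be uniform on $[0,1]^d$, $d\ge2$. There is $c=c(d)>0$ such that, for all large $n$ and every coupling,
$$\mathbb P\big(\|S_n-\sqrt n\,B\|_{L^2([0,1]^d)}\le c\log^{d-3/2}n\big)\le n^{-n}.$$

This improves Beck's exponent for $d\ge3$. For the uniform law the optimal error therefore lies between $\log^{d-3/2}n$ and $\log^{d-1/2}n$. We do not close this last gap.

The main ingredient is a dimension-free form of the KMT theorem for random signs.

**Theorem 3.** Let $v_1,\dots,v_n$ lie in the unit ball of a Hilbert space. One can couple i.i.d. uniform signs $\varepsilon_i$ with i.i.d. $N(0,1)$ variables $\xi_i$ so that, for all $k\le n$, $|u|\le1$ and $|\tau|\le c$,
$$\mathbb E\exp\Big(\tau\Big\langle u,\sum_{i\le k}(\varepsilon_i-\xi_i)v_i\Big\rangle\Big)\le\exp(C\tau^2\log 2n).$$
Here $c,C>0$ are absolute constants.

### Method and credit

We use a semigroup, as do Arras and Houdré [AH]. They turn a self-decomposition $G\overset{d}{=}e^{-s}G'+G_s$ of the target law into a Mehler semigroup. They then bound the distance to the target by a non-local Stein discrepancy, which they control through a Poincaré-type inequality.

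Here the target is Gaussian, and we replace $e^{-s}$ by $e^{-s\Lambda}$ for an operator $\Lambda$ adapted to partial sums. We bound the distance by a score, computed by flipping signs (Lemma 5), under the coercivity hypothesis (4) below. A second self-decomposition, in Section 5, makes successive errors add as if they were independent.

Several other ideas are borrowed:

- Transport along the semigroup comes from [OV, LNP].
- Score bounds by resampling come from [Bon]. See [Ru] for recent dimension-free bounds for a single sum.
- Stein's method was first used for the scalar KMT theorem in [Ch].
- The dyadic scheme in Section 7 is that of [KMT].
- Treating one coordinate by partial sums and the others by dyadic boxes comes from discrepancy theory [Ni].

## 2. Conventions and cited tools

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. For a measure $\mu$, let $\mu(g)=\int g\,d\mu$ and $\|g\|_\mu^2=\mu(g^2)$. A *white noise of intensity $\mu$* is a centered Gaussian linear functional $W$ with $\mathbb EW(g)^2=\mu(g^2)$. Couplings with a common marginal are glued without comment. Constants in Sections 2–6 are absolute unless indicated.

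Besides standard scalar tail bounds, Dudley's entropy bound and Gaussian concentration, we use the following results. In (T1) and (T2), $G$ and $G'$ are independent standard Gaussian vectors.

**(T1)** (Maurey–Pisier [Pi].) For smooth Lipschitz $H$ and $p\ge2$, $\|H(G)-\mathbb EH(G)\|_p\le C\sqrt p\,\big\||\nabla H(G)|\big\|_p$.

**(T2)** (Nelson [Ne].) If $\mathcal Uh(z)=\mathbb Eh(\frac12z+\frac{\sqrt3}2G')$, then $\|\mathcal Uh(G)\|_4\le\|h(G)\|_2$.

**(T3)** (Kyng–Luh–Song [KLS], extending [MSS].) For any finite family of vectors $u_i$ there are signs with $\|\sum\pm u_iu_i^T\|\le4\|\sum|u_i|^2u_iu_i^T\|^{1/2}$.

**(T4)** (Matrix Chernoff [Tr].) Suppose a sum of independent positive semidefinite $m\times m$ matrices, each of norm at most $b$, has mean $I$. Then its spectrum lies in $[\frac12,\frac32]$ except with probability $2me^{-c/b}$.

**(T5)** (Talagrand [Ta].) Let $x_1,\dots,x_N$ be i.i.d. with law $P$ on a finite set. Let $\Xi=\sup_\phi|\sum_i(\phi(x_i)-P(\phi))|$, over a class with $|\phi|_\infty\le b$ and $NP(\phi^2)\le\sigma^2$. For $t\ge1$, we have $\Xi\le C(\mathbb E\Xi+\sigma\sqrt t+bt)$ except with probability $e^{-t}$.

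## 3. An energy adapted to partial sums

Let $\mathcal X$ be a finite totally ordered set, and let $(v_x)_{x\in\mathcal X}$ be unit vectors. A *prefix function* is a function of the form
$$f(x)=1\{x\le z\}\langle u,v_x\rangle,\qquad z\in\mathcal X,\quad|u|\le1 .$$
Its restriction to a subset of $\mathcal X$ is again a prefix function.

Given a measure $\mu$ on $\mathcal X$ with weights $\mu_x>0$, define
$$M\theta(x)=\sum_{y\ge x}\langle v_x,v_y\rangle\theta(y)\mu_y,\qquad\mathcal E(g)=\|M^{-1}g\|_\mu^2 .$$
The matrix $M$ is triangular with positive diagonal, so it is invertible. By Cauchy–Schwarz, $\mathcal E(g)\ge\|g\|_\mu^2/\mu(\mathcal X)^2$.

**Lemma 4.** For every function $g$ and every $T>0$,
$$|g|_\infty^2\le2\|g\|_\mu\,\mathcal E(g)^{1/2}\le T^{-1}\big(\|g\|_\mu^2+T^2\mathcal E(g)\big).\tag{1}$$
For every prefix function $f$ and every $T>0$ there is $g$ with
$$\|f-g\|_\mu^2+T^2\mathcal E(g)\le T,\qquad|g|_\infty\le2.\tag{2}$$

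*Proof.* Write $g=M\theta$ and $a_x=\sum_{y\ge x}\theta(y)\mu_yv_y$, so that $g(x)=\langle a_x,v_x\rangle$. Apply $|a|^2-|a'|^2\le2\langle a,a-a'\rangle$ to consecutive terms and sum. This gives
$$|a_x|^2\le2\sum_{y\ge x}\theta(y)g(y)\mu_y,\tag{3}$$
and (1) follows.

For (2), take $\theta=(T+M)^{-1}f$ and $g=M\theta$, so that $f-g=T\theta$. By triangularity, $\theta(y)=0$ for $y>z$. Hence $\sum_{y\ge x}\theta(y)f(y)\mu_y=\langle u,a_x\rangle$. By (3),
$$0\le T\sum_{y\ge x}\theta(y)^2\mu_y\le|a_x|-\tfrac12|a_x|^2\le\tfrac12 .$$
Thus $|a_x|\le2$ for every $x$. Also $\|f-g\|_\mu^2+T^2\mathcal E(g)=2T^2\|\theta\|_\mu^2\le T$. ∎

## 4. Transport along a Mehler semigroup

**Lemma 5.** Let $w_i$ be finitely many vectors with $|w_i|^2\le\delta$ and $\Gamma:=I-\sum w_iw_i^T\succeq\kappa I$, where $\kappa>0$. Let $Y=\zeta+\sum\varepsilon_iw_i$, with $\zeta\sim N(0,\Gamma)$ independent of the signs. Let $q$ be the density of $Y$, and put $\rho(y)=y+\nabla\log q(y)$. Then, for every vector $a$ and every $p\ge2$,
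$$\|\langle a,\rho(Y)\rangle\|_p\le C_\kappa\sqrt p\,\min(1,\delta p)\Big(\sum_i\langle a,w_i\rangle^2\Big)^{1/2}.$$

*Proof.* Put $z_i=\langle w_i,\Gamma^{-1}\zeta\rangle$. The covariance matrix of $(z_i)$ has norm at most $1/\kappa$, and
$$s_i:=\operatorname{Var}z_i=\langle w_i,\Gamma^{-1}w_i\rangle\le\min(1,\delta)/\kappa .$$
We have $\nabla\log q(Y)=-\mathbb E[\Gamma^{-1}\zeta\mid Y]$ and $\zeta-\Gamma^{-1}\zeta=-\sum z_iw_i$. Therefore
$$\rho(Y)=\sum_i\mathbb E[\varepsilon_i-z_i\mid Y]\,w_i .$$

Let $y_i=z_i+s_i\varepsilon_i$. This is a function of $Y$ and $(\varepsilon_j)_{j\ne i}$. By Bayes' formula, the conditional mean of $\varepsilon_i$ given those variables is $\tanh y_i$. Since $\varepsilon_i-z_i=(1+s_i)\varepsilon_i-y_i$, we get $\langle a,\rho(Y)\rangle=\mathbb E[H\mid Y]$, where
$$H=\sum_ia_i\psi_i(y_i),\qquad a_i=\langle a,w_i\rangle,\qquad\psi_i(y)=(1+s_i)\tanh y-y .$$
It suffices to bound $\|H\|_p$.

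We have $|\psi_i'(y)|\le s_i+\min(1,y^2)$, so $\|\psi_i'(y_i)\|_p\le C_\kappa\min(1,\delta p)$. Apply (T1) conditionally on the signs, and then Minkowski's inequality in $L^{p/2}$:
$$\|H-\mathbb E[H\mid\varepsilon]\|_p\le C_\kappa\sqrt p\,\Big(\sum_ia_i^2\|\psi_i'(y_i)\|_p^2\Big)^{1/2}.$$
This has the required size.

Since $\psi_i$ is odd, $\mathbb E[H\mid\varepsilon]=\sum a_im_i\varepsilon_i$ with $m_i=\mathbb E[\psi_i(z_i+s_i)-\psi_i(z_i)]$. Here $|m_i|\le s_i(1+s_i)\le C_\kappa\min(1,\delta)$. Khintchine's inequality completes the proof. ∎

The next lemma replaces signs by Gaussians at bounded cost, provided enough Gaussian coordinates are already present.

**Lemma 6.** Let $D,D'$ be disjoint finite sets, and let $Q(h)=\langle h,\Lambda h\rangle$ be a positive definite form on $\mathbb R^{D\cup D'}$. Suppose that, for all $h$ and all $T\ge1$,
$$|h|^2\le K\big(|h_{D'}|^2+Q(h)\big),\tag{4}$$
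$$|h|_\infty^2\le KT^{-1}\big(|h|^2+T^2Q(h)\big).\tag{5}$$
Let $X$ have independent coordinates, which are uniform signs on $D$ and standard Gaussians on $D'$. Then $X$ can be coupled with a standard Gaussian vector $G$ so that
$$\mathbb Ee^{\tau\langle f,X-G\rangle}\le e^{C_K\tau^2}\qquad(|\tau|\le c_K)$$
for every $f$ satisfying
$$\inf_h\big(|f-h|^2+T^2Q(h)\big)\le T\quad\text{for all }T\ge1.\tag{6}$$

*Proof.* With $s=T^2$, condition (6) reads $\langle f,s\Lambda(I+s\Lambda)^{-1}f\rangle\le\sqrt s$. For $x\ge0$ we have $1-e^{-x}\le2x/(1+x)$ and $x^2e^{-2x}\le x/(1+x)$. Hence
$$\langle f,(I-e^{-\Lambda})f\rangle\le2,\qquad|\Lambda e^{-s\Lambda}f|\le s^{-3/4}\quad(s\ge1).\tag{7}$$

Let $Z$ be an independent standard Gaussian vector, and put
$$Y_s=e^{-s\Lambda}X+(I-e^{-2s\Lambda})^{1/2}Z .$$
The variable $\langle f,X-Y_1\rangle$ is a linear combination of independent signs and Gaussians. Its variance is $2\langle f,(I-e^{-\Lambda})f\rangle\le4$, so its $L^p$ norm is at most $C\sqrt p$.

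For $s\ge1$, the vector $Y_s$ has the form in Lemma 5, with $w_i=e^{-s\Lambda}e_i$ for $i\in D$. To check the hypotheses, take a unit vector $x$ and let $h=e^{-s\Lambda}x$. Then $\langle w_i,x\rangle=h_i$ and $|h|^2+sQ(h)\le1$. By (4), $(1+1/K)|h_D|^2\le1$, so we may take $\kappa=1/(K+1)$. By (5), we may take $\delta=K/\sqrt s$.

The density $q_s$ of $Y_s$ solves the Fokker–Planck equation
$$\partial_sq_s=\operatorname{div}(q_s\Lambda\rho_s),\qquad\rho_s(y)=y+\nabla\log q_s(y).$$
The density $q_s$ is a mixture of Gaussians with bounded centers and a common covariance $\succeq\kappa I$. So $\rho_s$ is smooth, and it is Lipschitz in $y$ uniformly in $s\ge1$. Consequently
$$\dot V_s=-\Lambda\rho_s(V_s),\qquad V_1=Y_1,$$
has a global solution, and $V_s$ has density $q_s$. By Lemma 5, for any vector $f$,
$$\int_1^\infty\|\langle f,\dot V_s\rangle\|_p\,ds\le C_K\sqrt p\int_1^\infty\min(1,p/\sqrt s)\,|\Lambda e^{-s\Lambda}f|\,ds .$$

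The right side is finite for every $f$. Hence $V_s$ converges to a limit $G$, which is standard Gaussian because $Y_s\to Z$. Under (7), the last integral is at most $8\sqrt p$, as one sees by splitting it at $s=p^2$. Thus $\|\langle f,X-G\rangle\|_p\le C_Kp$ for all $p\ge2$. This variable is centered, so expanding the exponential gives the claim. ∎

## 5. Proof of Theorem 3

By adding orthogonal components, we may assume $|v_i|=1$. For $A\subset\{1,\dots,n\}$, let $\mathcal E_A$ be the energy of Section 3 for the counting measure on $A$. Call $U\subset A$ *$K$-dense in $A$* if
$$|g|^2\le K\big(|g_U|^2+\mathcal E_A(g)\big)\qquad\text{for all }g\in\mathbb R^A .$$
We always take $K\ge1$. Put $\varphi(K)=2^{20}K^2$.

**Lemma 7.** Suppose $U$ is $K$-dense in $A$ and $K'$-dense in $A'$. Then $U$ splits into two possibly empty parts, each of which is $\varphi(K)$-dense in $A$ and $\varphi(K')$-dense in $A'$.

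*Proof.* Give $\mathbb R^A$ the Hilbert norm $[g]^2=|g_U|^2+T^2\mathcal E_A(g)$, where $T=512\sqrt K$. Then $|g|^2\le K[g]^2$. By (1), $|g|_\infty^2\le[g]^2/256$.

For $i\in U$, let $b_i$ represent evaluation at $i$ in this Hilbert space. These vectors have squared norm at most $1/256$, and $\sum b_ib_i^T\preceq I$. Define $b_i'$ from $A'$ in the same way. The vectors $u_i=b_i\oplus b_i'$ satisfy $|u_i|^2\le1/128$ and $\sum u_iu_i^T\preceq2I$.

By (T3) there is a partition $U=U_1\cup U_2$ with $\big||g_{U_1}|^2-|g_{U_2}|^2\big|\le\frac12[g]^2$, and likewise for $A'$. Both parts then satisfy $|g_{U_j}|^2\le\frac34[g]^2$. Hence both satisfy
$$|g_{U_j}|^2+T^2\mathcal E_A(g)\ge\tfrac14[g]^2\ge|g|^2/(4K).$$
Finally, $4KT^2=\varphi(K)$. The same argument applies to $A'$. ∎

**A partition into layers.** Put $A_0=A_1=\{1,\dots,n\}$ and $K_0=\varphi(\varphi(1))$. Suppose $A_k$ is nonempty and $\varphi(1)$-dense in $A_{k-1}$. It is also $1$-dense in itself. Lemma 7 splits it into $D_k$ and $A_{k+1}$, labelled so that $\#A_{k+1}\le\frac12\#A_k$. Both parts are $\varphi(1)$-dense in $A_k$ and $K_0$-dense in $A_{k-1}$.

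The procedure stops with $A_{m+1}=\emptyset$ for some $m\le1+\log_2n$. Put $D_{m+1}=\emptyset$. Then $D_1,\dots,D_m$ partition $\{1,\dots,n\}$, and $D_{k+1}$ is $K_0$-dense in $A_k$ for $1\le k\le m$.

**One layer.** Fix $k$. For $g\in\mathbb R^{A_k}$ put $J_kg=(g_{D_k},\frac12g_{D_{k+1}})$, and define
$$Q(h)=\min\{\mathcal E_{A_k}(g):J_kg=h\}.$$
This is a positive definite form on $\mathbb R^{D_k\cup D_{k+1}}$. If $g$ is the minimizer, then $|h|_\infty\le|g|_\infty$ and
$$|h|^2\le|g|^2\le4K_0\big(|h_{D_{k+1}}|^2+Q(h)\big).$$
Together with (1), this gives (4) and (5) for $D=D_k$, $D'=D_{k+1}$ and $K=5K_0$.

The map $J_k$ is a contraction and $Q(J_kg)\le\mathcal E_{A_k}(g)$. So (2) shows that $J_kf$ satisfies (6) for every prefix function $f$.

**The coupling.** We perform steps $k=m,m-1,\dots,1$. Step $k$ receives a standard Gaussian vector $\gamma_{k+1}\in\mathbb R^{D_{k+1}}$, where $\gamma_{m+1}$ is empty. Using fresh randomness, it applies the coupling of Lemma 6 to $(\varepsilon_{D_k},\gamma_{k+1})$. The result is a standard Gaussian vector $(Z_k,\gamma_{k+1}')$.

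The step then draws a fresh standard Gaussian $Z_k'\in\mathbb R^{D_k}$ and sets
$$\gamma_k=\tfrac12Z_k+\tfrac{\sqrt3}2Z_k',\qquad\eta_k=\tfrac{\sqrt3}2Z_k-\tfrac12Z_k' .$$
Thus $Z_k=\frac12\gamma_k+\frac{\sqrt3}2\eta_k$, and only $\gamma_k$ is passed to the next step.

By induction, after step $k$ the vectors $\gamma_k$, $(\eta_j)_{j\ge k}$ and $(\gamma_j')_{j>k}$ are independent standard Gaussians, and they are independent of the unused signs. Put $\gamma_1'=\gamma_1$ and
$$\xi_{D_k}=\tfrac12\gamma_k'+\tfrac{\sqrt3}2\eta_k .$$
Then $\xi$ is a standard Gaussian vector in $\mathbb R^n$.

**The error.** For a prefix function $f$, we have $\langle f,\varepsilon-\xi\rangle=\sum_{k=1}^mE_k$, where
$$E_k=\big\langle J_kf,\ (\varepsilon_{D_k},\gamma_{k+1})-(Z_k,\gamma'_{k+1})\big\rangle .$$
By Lemma 6, $\|e^{\tau E_k}\|_4\le e^{C\tau^2}$ for $|\tau|\le c$.

Let $h_k(\gamma_k)=\mathbb E[\exp(\tau\sum_{j<k}E_j)\mid\gamma_k]$, so that $h_1=1$. The steps $j<k$ depend on the earlier steps only through $\gamma_k$. Integrating out $Z_k'$ therefore gives
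$$h_{k+1}(\gamma_{k+1})=\mathbb E\big[e^{\tau E_k}\,\mathcal Uh_k(Z_k)\mid\gamma_{k+1}\big].$$
By Jensen's inequality, Hölder's inequality and (T2),
$$\|h_{k+1}(\gamma_{k+1})\|_2\le\|e^{\tau E_k}\|_4\,\|h_k(\gamma_k)\|_2 .$$
Hence $\mathbb Ee^{\tau\langle f,\varepsilon-\xi\rangle}=h_{m+1}\le e^{Cm\tau^2}$. ∎

## 6. Removing the randomness of the covariance

Applied to a random point set, Theorem 3 produces a white noise whose intensity is that point set. We now compare it with a white noise of deterministic intensity. We use the setting of Section 3.

**Lemma 8.** Let $\pi$ be a Poisson process on $\mathcal X$ whose intensity $\nu$ has full support and total mass $\lambda$. There is a linear operator $R$ on $\mathbb R^{\mathcal X}$, determined by $\pi$, such that $\|Rg\|_\nu=\|g\|_\pi$ for all $g$ and
$$\mathbb P\big(\|Rf-f\|_\nu^2>Ct\big)\le Ce^{-t}$$
for every prefix function $f$ and every $t\ge\log(3+\lambda)$.

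*Proof.* Condition on the number $N$ of points. The points are then i.i.d. with law $\nu/\lambda$. Put $\mu=N\nu/\lambda$.

It suffices to prove the statement for fixed $N\ge1$, with $\mu$ in place of $\nu$ and with $t\ge\log3N$. Indeed, we then use the operator $\sqrt{N/\lambda}\,R$, or $0$ if $N=0$. It satisfies
$$\|\sqrt{N/\lambda}\,Rf-f\|_\nu\le\|Rf-f\|_\mu+|\sqrt N-\sqrt\lambda|.$$
Except with probability $2e^{-t}$, we have $|\sqrt N-\sqrt\lambda|\le C\sqrt t$, and hence also $\log 3N\le Ct$.

From now on, norms, adjoints and projections refer to $L^2(\mu)$, and $\mathcal E$ is the energy for $\mu$.

*Step 1: scales.* For $j\ge0$, let $V_j$ be the span of the eigenvectors of $\mathcal E$ with eigenvalue at most $4^{-j}$. These spaces decrease, and $V_j=\{0\}$ when $2^j>N$. Let $\Pi_j$ be the projection onto $V_j$, and let $\Delta_j=\Pi_j-\Pi_{j+1}$. By (1),
$$|g|_\infty^2\le2^{1-j}\|g\|^2\qquad(g\in V_j).\tag{8}$$
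Equivalently, an orthonormal basis $(e_a)$ of $V_j$ satisfies $\sum_ae_a(x)^2\le2^{1-j}$ for all $x$. In particular $\dim V_j\le2N$.

Put $r_j=f-\Pi_jf$ and $f_j=\Delta_jf=r_{j+1}-r_j$. We claim that both choices $h_j=r_j$ and $h_j=f_j$ satisfy
$$\|h_j\|^2\le C2^j,\qquad|h_j|_\infty\le C.\tag{9}$$
Take $g$ from (2) with $T=2^j$, and let
$$h=\Pi_jf-g=\Pi_j(f-g)-(I-\Pi_j)g .$$
Both $\|h\|^2$ and $T^2\mathcal E(h)$ are at most $\|f-g\|^2+T^2\mathcal E(g)\le T$. So $|h|_\infty^2\le2$ by (1). Since $r_j=f-g-h$, the claim follows.

*Step 2: the operator.* Define $\Sigma$ by $\langle g,\Sigma h\rangle=\pi(gh)$, and put $H=\Sigma-I$. Choose a block Cholesky factorization $\Sigma=R^*R$ such that $RV_j\subset V_j$ and each diagonal block $\Theta_j=\Delta_jR\Delta_j$ is positive semidefinite. For singular $\Sigma$, take a subsequential limit of such factorizations of $\Sigma+\epsilon I$. Then $\|Rg\|=\|g\|_\pi$, and $R$ depends on neither $f$ nor $t$.

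Let $j_0$ be least with $2^{j_0}\ge C_0t$, where $C_0$ is a large constant. By (8) and (T4), except with probability $e^{-t}$, the compression of $\Sigma$ to $V_{j_0}$ has spectrum in $[\frac12,\frac32]$. We work on this event.

For $j\ge j_0$, the restriction $R_j=R|_{V_j}$ has singular values in $[\sqrt{1/2},\sqrt{3/2}]$. Moreover $\Pi_j\Sigma=R_j^*\Pi_jR$. Consequently
$$\|\Pi_jRh\|\le\sqrt2\,\|\Pi_jHh\|\qquad(h\perp V_j).\tag{10}$$

*Step 3: decomposition of the error.* Since $R$ preserves $V_{j_0}$,
$$\|(I-\Pi_{j_0})(Rf-f)\|^2\le\|Rr_{j_0}-r_{j_0}\|^2\le2\pi(r_{j_0}^2)+2\mu(r_{j_0}^2).$$
By (9) and Bernstein's inequality, this is at most $Ct$ except with probability $e^{-t}$.

For $j\ge j_0$, block triangularity gives
$$\Delta_j(Rf-f)=(\Theta_j-I)f_j+\Delta_jRr_j,$$
$$(\Theta_j^2-I)f_j=\Delta_jHf_j-\Delta_jR_j^*\Pi_{j+1}Rf_j .$$
Since $\Theta_j\succeq0$, we have $\|(\Theta_j-I)f_j\|\le\|(\Theta_j^2-I)f_j\|$. Applying (10) at levels $j$ and $j+1$ yields
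$$\|\Delta_j(Rf-f)\|\le3\|\Pi_jHf_j\|+2\|\Pi_jHr_j\|.$$
It remains to show that, for deterministic $h_j$ satisfying (9),
$$\Xi^2:=\sum_{j\ge j_0}\|\Pi_jHh_j\|^2\le Ct$$
except with probability $e^{-t}$.

*Step 4: concentration.* By (8) and (9),
$$\mathbb E\|\Pi_jHh_j\|^2\le\sum_a\mu(e_a^2h_j^2)\le C .$$
At most $1+\log_2N$ terms are nonzero, so $\mathbb E\Xi\le C\sqrt t$.

We can write $\Xi=\sup_\phi(\pi-\mu)(\phi)$, where $\phi=\sum_{j\ge j_0}g_jh_j$ with $g_j\in V_j$ and $\sum\|g_j\|^2\le1$. By (8) and (9),
$$|g_jh_j|_\infty\le C2^{-j/2}\|g_j\|,\qquad\mu(|g_jh_j|)\le C2^{j/2}\|g_j\|.$$
Hence $|\phi|_\infty\le Ct^{-1/2}$ and
$$\mu(\phi^2)\le C\sum_{j,k}2^{-|j-k|/2}\|g_j\|\|g_k\|\le C .$$
Now (T5) gives $\Xi\le C\sqrt t$ except with probability $e^{-t}$. ∎

We use the lemma as follows. Let $Z$ be a white noise of intensity $\nu$, independent of $\pi$. Given $\pi$, the functional $\hat Z(g)=Z(Rg)$ is a white noise of intensity $\pi$, and
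$$\hat Z(f)-Z(f)\sim N\big(0,\|Rf-f\|_\nu^2\big).\tag{11}$$

## 7. Poisson processes

From now on $L=\log n$. We say that a bound holds *with high probability* (w.h.p.) if its failure probability can be made smaller than any prescribed power of $1/n$ by enlarging the constants. Constants may depend on that power and on $d$. Union bounds over polynomially many events are thus allowed.

**Proposition 9.** Let $P$ be a probability measure on $\mathcal X$, and let $\mathcal F$ be a family of at most $(2n)^d$ prefix functions. Let $0<h\le n$ and $1\le m\le2n$. One can couple i.i.d. Poisson processes $\pi_i$ with i.i.d. white noises $W_i$, all of intensity $hP$, so that w.h.p.
$$\max_{k\le m}\max_{f\in\mathcal F}\Big|\sum_{i\le k}\big(\pi_i(f)-hP(f)-W_i(f)\big)\Big|\le CL\sqrt{\log2m}.$$

*Proof.* Discard points of zero mass. Let $q\in[4n^3,8n^3]$ be a power of two, and let $I_0=\{1,\dots,q\}$. For a dyadic interval $I\subset I_0$ put $\pi_I=\sum_{i\in I}\pi_i$. If $|I|\ge2$, let $I^-,I^+$ be its left and right halves, and put $\chi_I=1_{I^-}-1_{I^+}$.

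*Construction.* Draw $\pi_{I_0}$. Then treat the intervals with $|I|\ge2$ one at a time, in order of decreasing length. When $I$ is reached, $\pi_I$ is known. List its points with multiplicity as $x_1\le\dots\le x_N$. Assign them to the two halves by fresh signs, so that
$$\pi_{I^-}-\pi_{I^+}=\sum_i\varepsilon_i\delta_{x_i}.$$

Couple these signs with Gaussians $\xi_i$ by Theorem 3, applied to the vectors $v_{x_i}$. Given the past, $\hat Z_I(g)=\sum\xi_ig(x_i)$ is a white noise of intensity $\pi_I$. Glue to it a white noise $Z_I$ of intensity $|I|hP$, as in (11). The conditional law of $Z_I$ does not depend on the past, so the $Z_I$ are independent.

Take a further independent white noise $Z_*$ of intensity $qhP$, and set
$$W_i=\frac{Z_*}q+\sum_I\frac{\chi_I(i)}{|I|}Z_I .$$
By orthogonality of the Haar system, the $W_i$ are i.i.d. white noises of intensity $hP$.

*Error.* For fixed $k$ and $f$, the error equals
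$$\frac kq\big(\pi_{I_0}(f)-qhP(f)-Z_*(f)\big)+\sum_Ic_IE_I,$$
where
$$c_I=|I|^{-1}\sum_{i\le k}\chi_I(i),\qquad E_I=\pi_{I^-}(f)-\pi_{I^+}(f)-Z_I(f).$$
The first term is at most $C(m/q)(\sqrt{qhL}+L)\le CL$ w.h.p.

At most one interval of each length has $c_I\ne0$, and $0\le c_I\le\min(1,k/|I|)$. Hence $\sum c_I^2\le C\log2m$.

Let $\Omega_I$ be the event that $\pi_I$ has at most $n^C$ points and that the variance in (11) is at most $CL$. This event is determined by $\pi_I$, and it holds w.h.p. by Lemma 8. The map $i\mapsto f(x_i)$ is a prefix function. So Theorem 3, (11) and Cauchy–Schwarz give
$$\mathbb E\big[e^{\tau c_IE_I1_{\Omega_I}}\mid\text{past}\big]\le e^{C\tau^2c_I^2L}\qquad(|\tau|\le c).$$
Iterate over $I$ with $\tau=\pm c'/\sqrt{\log2m}$. By Markov's inequality, $|\sum c_IE_I|\le CL\sqrt{\log2m}$ w.h.p. A union bound over $k$ and $f$ finishes the proof. ∎

### Passing to orthants

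Write $X_1=(F_1^{-1}(U_1),\dots,F_d^{-1}(U_d))$, where the $F_j$ are the marginal distribution functions and each $U_j$ is uniform. Atoms are randomized independently in each coordinate, which preserves the hypothesis of Theorem 1(c). We have $X_1\le z$ if and only if $U_j\le F_j(z_j)$ for all $j$. So we may assume from now on that $P$ lives on $[0,1]^d$ and has uniform marginals.

For a Poisson process $\pi$ and a white noise $W$ of intensity $\lambda P$, write
$$\bar\pi(z)=\pi([0,z])-\lambda F(z),\qquad W(z)=W(1_{[0,z]}).$$
Then $\mathbb E(W(z)-W(z'))^2\le\lambda\sum_j|z_j-z_j'|$. By Dudley's bound and Gaussian concentration, $W$ has a continuous version, and a bridge satisfies
$$|B|_\infty\le C\sqrt L\quad\text{w.h.p.}\tag{12}$$
In particular Theorem 1 is trivial for bounded $n$, and we assume $n$ is large.

Consider the grid of mesh $1/b$, where $\lambda\le b\le2n$. The same Gaussian bounds show that $W$ oscillates by at most $C\sqrt L$ on every cell, w.h.p. Each coordinate slab of width $1/b$ contains a Poisson number of points with mean at most $1$. So $\bar\pi$ oscillates by at most $CL$ on every cell, w.h.p. Up to an error $CL$, it therefore suffices to couple the two processes on the grid.

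Order the cells $x\in\{1,\dots,b\}^d$ lexicographically, and let $\ell=1+\lceil\log_2b\rceil$. Use coordinates indexed by the dyadic boxes of $\{1,\dots,2^{\ell-1}\}^{d-1}$. The point $(x_2,\dots,x_d)$ lies in exactly $\ell^{d-1}$ such boxes. Let $v_x$ be the indicator vector of this set of boxes, divided by $\ell^{(d-1)/2}$.

Every grid orthant in the last $d-1$ coordinates is a disjoint union of at most $\ell^{d-1}$ dyadic boxes. Take $u$ to be the indicator vector of those boxes, divided by $\ell^{(d-1)/2}$. This shows that **the indicator of every grid orthant is $\ell^{d-1}$ times a prefix function.**

**Proposition 10.** Put $\alpha=d-1$ in general, and $\alpha=d-\frac32$ under the hypothesis of Theorem 1(c).

(i) For $2\le\lambda\le n$, one can couple $\pi$ and $W$ of intensity $\lambda P$ so that $|\bar\pi-W|_\infty\le CL\log^\alpha\lambda$ w.h.p.

(ii) One can couple i.i.d. $\pi_i$ with i.i.d. $W_i$, all of intensity $P$, so that $\max_{k\le2n}|\sum_{i\le k}(\bar\pi_i-W_i)|_\infty\le CL^{d+1/2}$ w.h.p.

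*Proof.* For (ii), apply Proposition 9 with $b=m=2n$ and $h=1$. For (i) with $\alpha=d-1$, take $b=\lceil\lambda\rceil$, $m=1$ and $h=\lambda$.

Under the hypothesis of (c), $P=\mathrm{Leb}\otimes P'$. The $b=\lceil\lambda\rceil$ slabs in the first coordinate then carry i.i.d. Poisson processes of intensity $(\lambda/b)P'$ on $[0,1]^{d-1}$. Apply Proposition 9 in dimension $d-1$, with $m=b$ and $h=\lambda/b$. The error is at most $C\ell^{d-2}L\sqrt{\log2b}$. ∎

## 8. Proof of Theorem 1

It remains to pass from a Poisson sample size to a fixed one. We use three elementary facts, in which $\mathbf 1=(1,\dots,1)$.

- $|S_k-S_{k'}|_\infty\le|k-k'|$.
- If $\pi=\sum_{i\le N}\delta_{X_i}$ has intensity $\lambda P$, then $\bar\pi(\mathbf 1)=N-\lambda$ and $S_N=\bar\pi-\bar\pi(\mathbf 1)F$.
- A white noise of intensity $\lambda P$ decomposes as $W=\sqrt\lambda\,B+\omega F$. Here $B$ is a bridge independent of $\omega=W(\mathbf 1)$.

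### Parts (a) and (c), for $d\ge2$

Here $\alpha>0$, and we must obtain the error $CL^{1+\alpha}$. Let $a$ be a large constant, and set
$$\beta=4a^2L,\qquad m_0=n,\qquad m_{j+1}=\sqrt{\beta m_j}.$$
Then $\log m_j\le2^{-j}L+\log\beta$. The first index $J$ with $m_J\le2\beta$ is $O(\log L)$.

We prove the following by downward induction on $j$. For every $k\le m_j$, one can couple $S_k$ with $\sqrt k$ times a bridge so that the error is at most $\delta_j$, except with probability $(J-j+1)n^{-r-1}$. Here
$$\delta_J=CL,\qquad\delta_j=\delta_{j+1}+CL\log^\alpha m_j .$$
This suffices, since $\delta_0\le CL\big(L^\alpha+(\log L)^{\alpha+1}\big)\le CL^{1+\alpha}$.

For $k\le2\beta$, any coupling works, by (12). Now let $2\beta<k\le m_j$, and put $\lambda=k-a\sqrt{kL}\ge k/2$. Take $(\pi,W)$ from Proposition 10(i), with error $\Delta=CL\log^\alpha m_j$. Define $N$, $B$ and $\omega$ as above. For large $a$, w.h.p.
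$$N\le k,\qquad|\omega|\le a\sqrt{kL},\qquad|N-\lambda-\omega|\le\Delta,\qquad|S_N-\sqrt\lambda B|_\infty\le2\Delta .$$

Put $k'=\lfloor k-\lambda-\omega\rfloor$ if $|\omega|\le a\sqrt{kL}$, and $k'=0$ otherwise. Then $0\le k'\le m_{j+1}$. The point of this choice is that $k'$ approximates $k-N$ and is independent of $B$.

Conditionally on $(\pi,W)$, use the induction hypothesis for the size $k'$ to draw an i.i.d. sequence $(X_i')$ and a bridge $B'$. Each of these two objects is independent of $(\pi,W)$. List the points of $\pi$ in random order, followed by the $X_i'$. This is an i.i.d. sequence with law $P$.

On the good event, $S_k=S_N+S'_{k-N}$ and $|k-N-k'|\le\Delta+1$. Therefore
$$|S_k-\sqrt\lambda B-\sqrt{k'}B'|_\infty\le3\Delta+1+\delta_{j+1}.$$
Since $k'$, $B$ and $B'$ are independent,
$$B''=\frac{\sqrt\lambda B+\sqrt{k'}B'}{\sqrt{\lambda+k'}}$$
is a bridge. On the good event, $|\sqrt{\lambda+k'}-\sqrt k|\le(|\omega|+1)/\sqrt k\le C\sqrt L$. By (12), replacing $\sqrt{\lambda+k'}\,B''$ with $\sqrt k\,B''$ costs at most $CL$ w.h.p. No constant depends on $j$, so the induction is complete.

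### Part (b)

Take $(\pi_i,W_i)_{i\le2n}$ from Proposition 10(ii), with error $\Delta=CL^{d+1/2}$. List the points of $\pi_1,\pi_2,\dots$, each group in random order, and continue with fresh samples. This gives the i.i.d. sequence $(X_i)$.

Let $N_t$ be the number of points in $\pi_1+\dots+\pi_t$, and write $W_i=\tilde B_i+\omega_iF$. W.h.p., for all $t\le2n$,
$$\Big|S_{N_t}-\sum_{i\le t}\tilde B_i\Big|_\infty\le2\Delta,\qquad\Big|N_t-t-\sum_{i\le t}\omega_i\Big|\le\Delta .$$
Using fresh randomness, draw $(N_t')$ from the conditional law of $(N_t)$ given $(\omega_i)$. Then $N'$ is independent of $(\tilde B_i)$, and $\max_t|N_t'-N_t|\le2\Delta$ w.h.p.

Apply Lemma 8 with $\mathcal X=\{1,\dots,2n\}$, $v_x=1\in\mathbb R$, counting measure $\nu$, and the Poisson process $\pi'(\{t\})=N_t'-N_{t-1}'$. Set
$$\hat B_t=\sum_s(R1_{\{t\}})(s)\,\tilde B_s .$$
Given $N'$, the $\hat B_t$ are independent, and $\hat B_t$ has the law of a sum of $\pi'(\{t\})$ independent bridges. Realize it as such a sum. List all the summands in order and continue with fresh bridges. The resulting $B_1,B_2,\dots$ are i.i.d. bridges given $N'$, hence also unconditionally.

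For $f=1_{\{1,\dots,t\}}$,
$$\sum_{i\le N_t'}B_i-\sum_{i\le t}\tilde B_i=\sum_s(Rf-f)(s)\,\tilde B_s .$$
Given $N'$, this is $\|Rf-f\|_\nu$ times a bridge. By Lemma 8 and (12), its norm is at most $CL$ w.h.p. Hence, w.h.p.,
$$\max_{t\le2n}\Big|S_{N_t'}-\sum_{i\le N_t'}B_i\Big|_\infty\le4\Delta+CL .$$

Finally, w.h.p. $N_{2n}'\ge n$ and all increments of $N'$ are at most $CL$. So every $k\le n$ is within $CL$ of some $N_t'$. By (12), w.h.p. every sum of at most $CL$ consecutive $B_i$ with $i\le2n$ has norm $O(L)$. This proves (b). ∎

## 9. Proof of Theorem 2

Round each sample point to a grid of mesh $n^{-2}$. Each summand of $S_n$ moves by at most $\sqrt d/n$ in $L^2$. So $S_n$ always lies within $\sqrt d$ of one of $n^{2dn}$ deterministic functions.

For $k\in\{1,2,\dots\}^d$, the functions $\phi_k(z)=\prod_j\sqrt2\cos(2\pi k_jz_j)$ are orthonormal, and
$$\int1\{x\le z\}\,\phi_k(z)\,dz=\prod_j\frac{-\sqrt2\sin(2\pi k_jx_j)}{2\pi k_j}.$$
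As functions of $x$, these integrals are centered and orthogonal. Hence the coefficients $\langle B,\phi_k\rangle$ are independent Gaussians with variances $\prod_j(2\pi k_j)^{-2}$.

The number $m$ of indices with $\prod k_j\le y$ is asymptotic to $y\log^{d-1}y/(d-1)!$. Take $y=An\log^{2-d}n$, with $A=A(d)$ so large that $m\ge3dn\log n$. The corresponding $m$ coefficients of $\sqrt nB$ have variances at least $\sigma^2=n(2\pi)^{-2d}y^{-2}$, and
$$m\sigma^2\ge c\log^{2d-3}n .$$

Their joint density is at most $(2\pi\sigma^2)^{-m/2}$. A ball of radius $\varrho$ in $\mathbb R^m$ has volume at most $(2\pi e\varrho^2/m)^{m/2}$. Take $\varrho^2=e^{-3}m\sigma^2$. Then $\sqrt nB$ lies in any fixed $L^2$ ball of radius $\varrho$ with probability at most $e^{-m}\le n^{-3dn}$.

A union bound over the $n^{2dn}$ functions gives
$$\mathbb P\big(\|S_n-\sqrt nB\|_{L^2}\le\varrho-\sqrt d\big)\le n^{-dn}.$$
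Since $\varrho\ge c\log^{d-3/2}n\to\infty$, the theorem follows. ∎
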